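\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\an}{an}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Cb}{Cb}
\newcommand{\M}{\mathcal M}
\newcommand{\fB}{\mathfrak B}
\newcommand{\s}{\subseteq}

\begin{document}
\title{Strongly minimal analytic structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a complete valued field with a countable dense subset, either of characteristic zero (including $\mathbb R$ and $\mathbb C$) or algebraically closed. We prove that an uncountable strongly minimal structure whose basic relations are analytic over $K$ is locally modular or interprets a field. The structure is not required to be definable in any tame expansion of $K$, and nothing is assumed about the sets defined with quantifiers. In particular, Hrushovski's counterexample to Zilber's trichotomy has no analytic model over these fields. One step holds for all strongly minimal structures: a failure of local modularity is always witnessed by an existential formula. Over every imperfect $K$ the theorem is false.
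\end{abstract}

\section{Introduction and Preliminaries}

\subsection{Introduction}

A Desarguesian plane determines its ring of coordinates \cite{Art}. Zilber predicted that, in the presence of a strong enough theory of dimension, any sufficiently large family of curves can play the role of the lines.

\begin{conjecture*}[Zilber's trichotomy]
A strongly minimal structure which is not locally modular interprets an infinite field.
\end{conjecture*}

Hrushovski refuted the conjecture in \cite{Hru}. It does hold for Zariski geometries \cite{HZ}, and for strongly minimal structures definable in several tame fields. For algebraically closed fields this is due to Rabinovich \cite{Rab}, Hasson and Sustretov \cite{HS}, Castle \cite{Cas}, and Castle, Hasson and Ye \cite{CHY}. For algebraically closed valued fields, expansions of groups were treated by Kowalski and Randriambololona \cite{KR}, Pinzon \cite{Pin}, and Hasson, Onshuus and Pinzon \cite{HOP}, and the general definable case in \cite{CHY}. For o-minimal fields and their convex valuations see \cite{EHP,CasO,CH}.

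In all these results every definable set is known in advance to be well behaved. Yet the tools which produce the field in \cite{KR,Pin}, namely the implicit function theorem and the continuity of roots, are local facts about analytic functions. This suggests asking whether it is enough for the basic relations to be analytic. There is a reason to doubt it. Zilber proposed that Hrushovski's constructions have analytic prototypes \cite{Zil}, and Wilkie and Koiran found one, of infinite rank, using a generic entire function \cite{Wil,Koi}. We show that the strongly minimal counterexamples have none.

Throughout, $K$ is $\mathbb R$, $\mathbb C$, or a field complete for a non-trivial non-archimedean absolute value, and $K$ has a countable dense subset. A map on an open subset of $K^r$ is \emph{analytic} if it is locally given by convergent power series.

\begin{defi}
A subset of $K^n$ is \emph{$\sigma$-analytic} if it is a countable union of images of analytic maps defined on open subsets of spaces $K^r$, $r\geq 0$. A structure $\M=(M,\ldots)$ is \emph{analytic over $K$} if $M$ is an uncountable $\sigma$-analytic subset of some $K^n$ and, for each basic relation $R\s M^k$, both $R$ and $M^k\setminus R$ are $\sigma$-analytic.
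\end{defi}

Functions are identified with their graphs. Our main result is:

\begin{thm}\label{main}
Assume that $K$ has characteristic zero or is algebraically closed. If $\M$ is strongly minimal, analytic over $K$ and not locally modular, then $\M$ interprets an algebraically closed field.
\end{thm}

By Lemma \ref{cells} below, the theorem applies when $M$ is an analytic submanifold of $K^n$ of positive dimension and the basic relations are closed analytic subsets of its powers. There is no condition of compactness or properness. For instance the relations may be zero sets of arbitrary entire functions on $\mathbb C$ or $\mathbb C_p$, even if the field expanded by those functions defines the integers. The theorem also applies to the structures definable in Lipshitz's analytic expansion of an algebraically closed $K$ \cite{Lip}, in every characteristic. The characteristic zero case of such expansions is raised in the introductions of \cite{HOP,CHY}.

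Theorem \ref{main} is the combination of two statements. The first, Proposition \ref{witness}, says that in any strongly minimal structure a failure of local modularity is witnessed by an existential formula. The second says that a single analytic family of curves is enough.

\begin{thm}\label{onefamily}
Let $K$ be as in Theorem \ref{main}, and let $\M$ be any strongly minimal structure on an uncountable $\sigma$-analytic set. Suppose that $\M$ defines an almost disjoint family of plane curves of rank at least $2$ whose graph is $\sigma$-analytic. Then $\M$ interprets an algebraically closed field.
\end{thm}

Some hypothesis on $K$ is needed.

\begin{thm}\label{imperfect}
If $K$ is not perfect, every countable theory with infinite models has a model which is analytic over $K$. So Theorem \ref{main} fails over $K$.
\end{thm}

We leave open the case of perfect fields of positive characteristic which are not algebraically closed. We also do not identify the field that is interpreted.

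The proof of Theorem \ref{onefamily} starts by counting intersection points, to show that Morley rank cannot increase on passing to a limit. The idea of this step is Castle's detection of closures \cite{Cas,CHY}, and the use of a purity theorem to bound the dimension of $M$ comes from the same papers. We need different proofs, because here the closure of a definable curve may have interior and a definable set need not be $\sigma$-analytic. Next we subtract one curve from the other curves through a point, as in \cite{HS,Pin}, and rescale. The limit is a family of affine maps. We show that $\M$ sees this limit once finitely many parameters are added, and this gives a group configuration.

The paper is organized as follows. The rest of this section contains the preliminaries. In Section \ref{existential} we study existential formulas and construct a good family of curves. Section \ref{limits} contains the counting argument. In Section \ref{field} we find the field and prove Theorems \ref{main} and \ref{onefamily}. Theorem \ref{imperfect} is proved in Section \ref{imperfectCase}.

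\subsection{Preliminaries on Model Theory}

We refer to \cite{Pil} for background. From now on $\M$ is an uncountable strongly minimal structure in a countable relational language, so it is saturated. The restriction on the language is harmless, since one formula witnesses non local modularity.

We write $\rk$ for Morley rank. A tuple in $M^n$ is \emph{independent} if it has rank $n$. It is a \emph{circuit} if it is dependent and its proper subtuples are independent. We write $\Cb(a/b)$ for the canonical base of the strong type of $a$ over $b$. A definable set has only finitely many types of maximal rank. For each formula, $\exists^\infty$ is equivalent to $\exists^{\geq m}$ for some $m$.

A \emph{plane curve} is a definable subset of $M^2$ of rank $1$. A definable family $(X_t)_{t\in Q}$ of plane curves, with $Q\s M^k$, is \emph{almost disjoint} if each $X_t$ has infinite intersection with $X_{t'}$ for only finitely many $t'$. Its rank is $\rk Q$. The structure $\M$ is not locally modular if and only if there are $z\in M^2$ and a tuple $t$ with
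\begin{equation}\label{nonlinear}
\rk(z/t)=1\quad\text{and}\quad \rk\Cb(z/t)\geq 2 .
\end{equation}
Non local modularity is not affected by naming countably many constants.

\subsection{Group Configurations}

We use Hrushovski's group configuration theorem together with his classification of groups acting on strongly minimal sets. See Chapters 5 and 1 of \cite{Pil}.

\begin{fact}\label{config}
Suppose that, over some set of parameters:
\begin{enumerate}
\item $a,b,c$ are tuples of rank $r$, pairwise independent, and each is algebraic over the other two;
\item $x,y,z\in M$ and $x\notin\acl(a,b)$;
\item $x,y$ are interalgebraic over $a$, $y,z$ are interalgebraic over $b$, and $x,z$ are interalgebraic over $c$;
\item $a,b,c$ are algebraic over $\Cb(x,y/a)$, $\Cb(y,z/b)$, $\Cb(x,z/c)$ respectively.
\end{enumerate}
Then $\M$ interprets a connected group of rank $r$ acting faithfully and transitively on a strongly minimal set. If $r\geq 2$, then $\M$ interprets an algebraically closed field.
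\end{fact}

\subsection{Preliminaries on valued fields}

Until Section \ref{imperfectCase}, $K$ has characteristic zero or is algebraically closed of characteristic $p$. In characteristic zero, \emph{regular} means analytic. In characteristic $p$, a map is \emph{regular} if locally each of its components is a $p^m$-th root of an analytic function, for some $m$. Regular maps are closed under composition. We often use the identity theorem: the zero set of a non-zero power series is nowhere dense in any polydisc where the series converges.

An \emph{$r$-cell} is, up to a permutation of coordinates, the graph of a regular map on a non-empty open subset of $K^r$. These $r$ coordinates are called \emph{free}, and we use them as a chart. Cells are $\sigma$-analytic, as one sees by composing with a power of Frobenius.

\begin{lemma}\label{cells}
\begin{enumerate}
\item Zero sets of analytic maps are $\sigma$-analytic. The $\sigma$-analytic sets are closed under products, projections, countable unions and finite intersections.
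\item The image of a regular map on an open subset of $K^r$ is a countable union of cells of dimension at most $r$, in each of which every coordinate that is not free is a regular function of the preceding free coordinates.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f\neq 0$ be a series converging on a polydisc in $K^r$. We first show that its zeros are covered by countably many $(r-1)$-cells. Let $\mathcal F$ be the smallest ring of series which contains $f$ and the coordinates and is closed under partial derivatives. In characteristic $p$, close it also under $p$-th roots of series whose partial derivatives are all zero. Then $\mathcal F$ is countable. By the implicit function theorem it is enough to find, for each zero $a$ of $f$, some $g\in\mathcal F$ with $g(a)=0$ and $dg(a)\neq 0$.

If there is none, the ideal $J=\{g\in\mathcal F:g(a)=0\}$ is closed under derivatives. In characteristic zero this gives $f=0$. In characteristic $p$, take $0\neq g\in J$ of least order at $a$, and write $g=\sum_\alpha x^\alpha g_\alpha^p$ with $0\leq\alpha_i<p$. Each $g_\alpha^p$ is obtained from $g$ by a differential operator with coefficients in $\mathbb F_p[x]$, so $g_\alpha\in J$. Some $g_\alpha$ has smaller order than $g$, a contradiction.

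Restricting to these cells and using induction on $r$, we see that zero sets are $\sigma$-analytic. The intersection of the images of $g$ and $g'$ is the image of the zero set of $g(x)-g'(x')$. The rest of (1) is clear.

For (2) we use induction on $r$, and we may work locally. We treat the components $g_1,g_2,\ldots$ of the map in order. Suppose that, after a regular change of coordinates, $g_1,\ldots,g_{i-1}$ depend only on $x_1,\ldots,x_s$, and that $x_1,\ldots,x_s$ are among them. If $g_i$ also depends only on $x_1,\ldots,x_s$, we continue. Otherwise, put $h=g_i$ in characteristic zero. In characteristic $p$, put $h=g_i^{1/p^e}$, where $e\in\mathbb Z$ is largest such that all exponents of $x_{s+1},\ldots,x_r$ in $g_i$ lie in $p^e\mathbb Z$. Then $h$ is analytic in $x_{s+1},\ldots,x_r$ and suitable $p$-power roots of $x_1,\ldots,x_s$, and $\partial h/\partial x_j\neq 0$ for some $j>s$. The zeros of this derivative are covered by $(r-1)$-cells, to which the induction hypothesis applies. Elsewhere the inverse function theorem lets us replace the coordinate $x_j$ by $h$, and then by $g_i$.
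\end{proof}

By a \emph{base} we mean a countable elementary submodel $\fB$ of a large enough fragment of the universe of sets, containing $K$ and $\M$. This is a convenient way to fix a countable supply of cells and functions closed under all our constructions. A countable set which belongs to $\fB$ is contained in $\fB$. So each $\sigma$-analytic set in $\fB$ is a union of cells in $\fB$.

For $A\s K$ let $\an(A)$ be the set of values $g(a)$, where $g\in\fB$ is a regular function on an open set and $a$ is a tuple from $A$. This is a closure operator, and it satisfies exchange. Indeed, let $y=g(a,x)\notin\an(a)$. We may assume that no coordinate of $a$ is in the closure of the preceding ones. Apply Lemma \ref{cells}(2) to $(a,x)\mapsto(a,g(a,x),x)$. In a cell containing our point, the coordinates $a,y$ are free, so $x$ is not, and $x\in\an(a,y)$.

We write $\dim(a/A)$ for the associated dimension. A point of an $r$-cell of $\fB$ is \emph{generic} if it has dimension $r$. The points which are generic over a given countable set are comeager in the cell, because graphs of regular functions are nowhere dense.

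\begin{lemma}\label{locus}
Let $Z\in\fB$ be $\sigma$-analytic, let $a\in Z$, and choose a basis among the coordinates of $a$. There is a cell $C\in\fB$ with $a\in C\s Z$ whose free coordinates are that basis. Any two cells of $\fB$ in which $a$ is generic agree near $a$.
\end{lemma}

\begin{proof}
By definition $a$ lies in a cell $C'\in\fB$ with these free coordinates. The projection of $C'\cap Z$ to them is a union of cells of $\fB$. A cell containing the projection of $a$ must be open, and we restrict $C'$ to it. For the last statement apply this to the intersection of the two cells.
\end{proof}

We call the germ of $C$ the \emph{locus} of $a$. The locus of $a$ over $b$ is the fibre over $b$ of the locus of $(a,b)$. The following consequences are used without mention, also over parameters. The points of a finite fibre $Z_b$ lie in $\an(b)$. The generic points of the locus near $a$ have the same dependencies among their coordinates as $a$. If $a$ is generic in $K^r$ and $g\in\fB$ is regular, then in characteristic zero $dg(a)$ has rank $\dim(g(a))$. In any characteristic, if $g(a)$ is also generic in $K^r$, then $g$ has a regular inverse near $a$.

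\begin{fact}[Continuity of roots]\label{roots}
Let $\Phi(\xi,\tau)$ be a regular map from a neighborhood of $(\xi_0,\tau_0)\in K^d\times K^m$ to $K^d$, vanishing at that point. In characteristic zero assume that $\partial_\xi\Phi(\xi_0,\tau_0)$ is invertible. In characteristic $p$ assume that $\xi_0$ is an isolated zero of $\Phi(\cdot,\tau_0)$. Then for each neighborhood $U$ of $\xi_0$ and all $\tau$ close enough to $\tau_0$, the map $\Phi(\cdot,\tau)$ has a zero in $U$.
\end{fact}

The first case is the implicit function theorem. In the second, $K$ is algebraically closed and we may assume that $\Phi$ is analytic. The germ $\{\Phi=0\}$ is finite over $(K^m,\tau_0)$ by Weierstrass preparation and has dimension $m$, so it maps onto a neighborhood of $\tau_0$. See \cite{Abh,BGR}.

\section{Some facts on existential formulas}\label{existential}

This section does not use $K$. Fix a countable family $\mathcal L$ of $\emptyset$-definable relations of $\M$. A formula is \emph{positive} if it is built from $\mathcal L$, $=$, $\neq$ and any named constants using $\wedge$, $\vee$ and $\exists$. A \emph{positive set} is one defined by such a formula. Positive formulas are closed under $\exists^\infty$. Let $\cl(A)$ be the union of the finite subsets of $M$ which are positive over $A$.

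\subsection{Some reductions}

\begin{lemma}\label{closure}
\begin{enumerate}
\item If $Z$ and $W$ are positive over $A$ and $Z$ is finite, then $Z\setminus W$ is positive over $A$.
\item $\cl(\cl(A))=\cl(A)$.
\item If $I$ is an independent tuple and $J$ is a tuple from $\cl(I)$, then $\cl(J)=\acl(J)\cap\cl(I)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $m=|Z\cap W|$. A point of $Z$ is outside $W$ if and only if there are $m$ distinct points of $Z\cap W$ different from it.

(2) Let $b$ lie in a finite set $Z$ positive over $A$, and let $c$ lie in a finite positive set $W_b$. By (1) we may remove from $Z$ those $b'$ for which $W_{b'}$ is infinite. Then $\bigcup_{b'\in Z}W_{b'}$ is finite and positive over $A$.

(3) Write $I=I_0x$, and let $y\in\cl(I)$ be witnessed by $\varphi(I_0,x,y)$. The subset of $M^2$ defined by $\varphi(I_0,\cdot,\cdot)$ has rank at most $1$. If $y\in\acl(I_0)$, the formula $\exists^\infty x\,\varphi$ shows that $y\in\cl(I_0)$. If $y\notin\acl(I_0)$, the fibre over $y$ is finite, so $x\in\cl(I_0y)$. By the second remark we can exchange elements of $I$, without changing $\cl(I)$, until $I$ contains a basis of $J$. The first remark then lets us discard the other elements of $I$ one at a time.
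\end{proof}

Call a tuple \emph{positive} if it lies in $\cl(I)$ for some independent $I$. By the lemma, this means that it lies in the closure of any of its own bases, and this depends only on its type. A point of maximal rank in a positive set is positive. A positive circuit of length $n$ lies in a positive set of rank $n-1$.

\begin{lemma}\label{isolate}
A positive circuit $a$ of length $n$ lies in a positive set of rank $n-1$ all of whose points of rank $n-1$ satisfy the same positive formulas as $a$. All these points are circuits.
\end{lemma}

\begin{proof}
Take a positive set $Z\ni a$ of rank $n-1$. Let $q$ be one of its finitely many types of that rank. If some positive formula holds of $a$ and is not in $q$, intersect $Z$ with it. Suppose instead that a positive $\psi\in q$ fails for $a$. Choose $n-1$ coordinates which are independent in $q$. By Lemma \ref{closure}(1), there is a positive formula true of $a$ which is inconsistent with $\psi$ whenever these coordinates are independent. Intersecting with it removes $q$.

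Each coordinate of $a$ lies in a finite fibre of $Z$ over the other coordinates. This is the negation of a positive condition, so the remaining points of rank $n-1$ are circuits.
\end{proof}

The next result is in the spirit of the model completeness of trivial strongly minimal structures with constants for a model \cite{GHLLM}.

\begin{prop}\label{witness}
Let $\mathcal L$ consist of the basic relations and their complements, and name the elements of a countable $N\prec\M$. If $\M$ is not locally modular, some positive tuple $(z,t)$ satisfies \eqref{nonlinear}.
\end{prop}

\begin{proof}
Suppose that there is no such tuple. We prove that all tuples are positive, which is a contradiction.

\emph{Step 1: computing elements of $\cl(g)$ one variable at a time.} Let $(R,x,r,w)$ be a positive tuple such that $(x,r,w)$ is a circuit over $R$, where $x,r\in M$ and $w$ is a non-empty tuple. Then $e=\Cb(x,r/Rw)$ has rank at most $1$, so $e\in\acl(x,r)$. Let $(x',r')$ be an independent realization of the strong type of $(x,r)$ over $Rw$. The enlarged tuple is still positive. Moreover $(x',x,r,r')$ is a circuit, and $(r',w)$ is a circuit over $Rx'$.

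Now let $(g_1,\ldots,g_m,y)$ be a positive circuit with $m\geq2$. Take a conjugate $(r_0,\rho,R',y)$ of it, with $r_0,R'$ independent over $g$. Then $(g_1,\ldots,g_m,r_0,\rho)$ is a circuit over $R'$. Apply the previous paragraph to $(g_1,r_0)$, obtaining $(x'_1,r_1)$, then to $(g_2,r_1)$, and so on. At the end $(r_m,\rho)$ is a circuit over $R'x'_1\ldots x'_m$. Put $R=(R',r_0,x'_1,\ldots,x'_m)$, which we may take independent over $g$. Then
\[
(x'_i,g_i,r_{i-1},r_i)\text{ is a positive circuit for each }i,\qquad y\in\cl(R,r_m).
\]
Let $Z_i$ be the set given by Lemma \ref{isolate} for the $i$-th circuit, and let $\varphi(R,r_m,y)$ witness the last condition. Let $\Theta(g,R;r_1,\ldots,r_m,y)$ be the conjunction of these $m+1$ positive conditions.

\emph{Step 2: counting.} Call $a\in M^n$ \emph{free} if it lies in no positive set of rank less than $n$. Every positive formula true of a free tuple is true of an independent tuple $g$. We prove the converse.

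Suppose $\exists y\,\theta(g,y)$ holds, with $\theta$ quantifier free. We can choose the witnesses one at a time in $\cl(g)$, since a cofinite set meets $N$. For each witness take a formula $\Theta$ as in Step 1, with new parameters $R$ independent over $a$, $g$ and the previous parameters. For a witness algebraic over a single $g_i$, or lying in $N$, use instead one positive formula with a finite fibre over $g_i$, or an equation. Note that the coordinates of the free tuple $a$ are outside $N=\acl(\emptyset)$.

We claim that $\Theta$ has the same finite number of solutions over $(a,R)$ as over $(g,R)$. It is enough to see that, for either tuple and along every sequence of choices, each equation is solved over an independent tuple. For $r_i$ this holds because $r_{i-1}$ is interalgebraic with $r_0$ over the $x'_j$ and the given tuple. For $y$ we need $r_m\notin\acl(R)$. For $g$, or any tuple independent over $R$, this holds because $g_m\in\acl(R,g_{<m},r_m)$. If it failed for $a$, then $a$ would lie in a set of rank less than $n$ which is positive over $(R,r_m)\s\acl(R)$. The type of these parameters over $Na$ is finitely satisfiable in $N$, and rank is definable. So we could take the parameters in $N$, and $a$ would not be free. This proves the claim.

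Now let $\Theta$ be the conjunction of the formulas for all the witnesses. The tuple $(a,R)$ is free, as one sees by applying $\exists^\infty$ to the variables $R$. The formula $\Theta\wedge\neg\theta$ is positive, by the choice of $\mathcal L$. So it has at most as many solutions over $(a,R)$ as over $(g,R)$, and there it has fewer solutions than $\Theta$. Hence $\exists y\,\theta(a,y)$ holds.

\emph{Step 3: back and forth.} Let $a$ be any tuple and $I$ a maximal free subtuple. If $Ib$ is not free, then $b\in\cl(I)$. In particular $a$ lies in a finite positive set $Z_I$.

Let $b\notin\cl(a)$, so that $Ib$ is free, and let $\psi$ be positive. We have
\[
\{\tilde a\in Z_I:\psi(\tilde a,b)\}\s\{\tilde a\in Z_I:\exists^\infty y\,\psi(\tilde a,y)\}.
\]
By Step 2 both sets have the size they have for an independent tuple, so they are equal. Thus $\psi(a,b)$ holds if and only if $\exists^\infty y\,\psi(a,y)$ does.

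Suppose that $a$ and $a'$ satisfy the same positive formulas, and let $b\in M$. We find $b'$ such that $ab$ and $a'b'$ do too. If $b\notin\cl(a)$, any $b'\notin\acl(a')$ works, by the last paragraph. If $b$ lies in a finite positive set $W_a$, then by inclusion and exclusion each Boolean combination of positive formulas has as many solutions in $W_a$ as in $W_{a'}$, and we find $b'\in W_{a'}$.

So the positive formulas determine types. By Step 2 free tuples are independent, and therefore every tuple is positive.
\end{proof}

\subsection{Good families of curves}

\begin{defi}
A \emph{good family of curves} is a positive set $X\s M^2\times M^2$ of rank $3$ whose points of rank $3$, called \emph{incidences}, satisfy:
\begin{enumerate}
\item[(X1)] Every incidence is a circuit.
\item[(X2)] If $(z,t)$ and $(z',t)$ are incidences and $z'\notin\acl(z,t)$, then $t\in\cl(z,z')$. In particular $(z,z')$ is an independent quadruple.
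\end{enumerate}
\end{defi}

Any independent triple, placed in any three of the coordinates, extends to an incidence.

\begin{prop}\label{goodfamily}
If some positive tuple satisfies \eqref{nonlinear}, then after naming finitely many constants there is a good family of curves.
\end{prop}

\begin{proof}
Let $(z,t)$ be such a tuple, and let $e=\Cb(z/t)$ have rank $r\geq2$. Neither coordinate of $z$ is algebraic over $t$. Take a Morley sequence $z_1,\ldots,z_r,z$ in the strong type of $z$ over $t$. It is a positive tuple. As long as $e\notin\acl(z_{<i})$, the point $z_i$ has rank $2$ over $z_{<i}$ and lowers the rank of $e$ by one. So $(z_1,\ldots,z_r)$ is independent and $e$ is algebraic over it. Name all its coordinates except the second coordinates of $z_1$ and $z_2$, and let $t$ now denote the pair of these two. Then $t$ is interalgebraic with $\Cb(z/t)$, and $(z,t)$ is a positive circuit.

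Let $X$ be given by Lemma \ref{isolate}, so that (X1) holds. Let $z'\in X_t\setminus\acl(z,t)$. If $\rk(z/z')=1$, then $\Cb(z/t)$, and hence $t$, is algebraic over $z'$. This is impossible, since $\rk(z',t)=3$. So $\rk(z,z')=4$. If some $t'\notin\acl(z,z')$ had $z,z'\in X_{t'}$, then $(z,t')$ would be an incidence and $X_{t'}$ would have rank $1$, giving $\rk(z,z',t')\leq4$. So there is no such $t'$.

Hence $(z,t)$ does not satisfy the positive formula ``for infinitely many $z'\in X_t$ there are infinitely many $t'$ with $z,z'\in X_{t'}$''. Then no incidence satisfies it, and (X2) follows.
\end{proof}

\section{Limits of definable sets}\label{limits}

In this section and the next we assume that $M$, the basic relations of $\M$ and the relations in $\mathcal L$ are $\sigma$-analytic, and that $X$ is a good family of curves. Fix a base $\fB$ containing these data. Positive sets are $\sigma$-analytic, so $\cl(A)\s\an(A)$. Let $d\geq1$ be the largest dimension of a cell contained in $M$.

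\subsection{Comparing rank and dimension}

A tuple $a$ from $M$ is \emph{coherent} if it is positive and $\dim(a)=d\rk(a)$. By Lemma \ref{closure}(3), all subtuples $b,c$ of a coherent tuple satisfy $\dim(b/c)=d\rk(b/c)$. Say that $x\in M$ is \emph{general} over $a$ if $\dim(x/a)=d$ and $x\notin\acl(a)$. Such elements are dense in every $d$-cell of $\fB$ contained in $M$. A coherent tuple stays coherent when we add an element general over it, or an element of its closure $\cl$.

We also need some control of the formulas which are not positive. Let $A=\fB\cap M$. Call a tuple $a$ from $M$ \emph{typical} if $a_i\in\acl(Ab)$ implies $a_i\in\an(b)$, for each $i$ and each subtuple $b$. Then $\dim(b/c)\leq d\rk(b/Ac)$ for all subtuples $b,c$.

\begin{lemma}\label{typical}
All definable sets of $\M$ are Borel. In each cell $C\s M^n$ of $\fB$, the typical generic points are comeager.
\end{lemma}

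\begin{proof}
The basic relations are Borel by Lemma \ref{cells}. Let $Z\s M^{k}\times M$ be definable and Borel. The set of points with cofinite fibre is Borel, because by uniform finiteness it can be recognized by testing finitely many fixed elements of $M$. The other fibres are finite. So the projection of $Z$ is Borel by the Lusin--Novikov theorem \cite[18.10]{Kec}.

Let $a\in C$ be generic, with $a_i\notin\an(b)$. Near $a$ we can choose free coordinates such that, when one particular coordinate varies, $b$ stays constant and $a_i$ varies injectively. A formula over $A$ with finite fibres over $b$ holds at only finitely many points of each such line. By the Kuratowski--Ulam theorem \cite[8.41]{Kec} it defines a meager subset of the chart. There are countably many formulas and countably many charts in $\fB$.
\end{proof}

The definition of typical and this lemma apply to any larger base as well.

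\subsection{Counting intersections}

Let $a\in M^n$ be a tuple each of whose coordinates is general over $\emptyset$. The coordinates may depend on one another in any way. We say that a sequence of tuples \emph{converges} to $a$ if, for each $i$, the $i$-th coordinates converge to $a_i$ inside the locus of $a_i$.

\begin{prop}\label{counting}
Let $Z\s M^n$ be a positive set of rank less than $n$. Suppose that a sequence of coherent circuits in $Z$ converges to $a$. If $\rk(a)\geq n-1$, then $a$ is a circuit.
\end{prop}

\begin{proof}
We have $n\geq2$, since otherwise $Z$ is finite and $a$ is algebraic. Suppose that $a$ is not a circuit. After renumbering, either $a$ is independent or $a_{<n}$ is dependent.

Choose $x,s_1,\ldots,s_n$ successively general over $a$, and extend each $(x,a_i,s_i)$ to an incidence $(x,a_i,t^i)$, where $s_i$ is the first coordinate of $t^i$. Each of these incidences is coherent. Put $t=(t^1,\ldots,t^n)$. For $J\s\{1,\ldots,n\}$ we have:
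\begin{equation}\label{star}
\begin{gathered}
\text{if $\xi\notin\acl(x,t^J)$ and $(\xi,y_i,t^i)$ is an incidence for all $i\in J$,}\\
\text{then $(\xi,y_J)$ is independent over $(x,a_J)$.}
\end{gathered}
\end{equation}
Indeed, $(\xi,t^J)$ has rank $|J|+1$ over $(x,a_J)$, and by (X2) it is algebraic over $(x,a_J,\xi,y_J)$.

\emph{Step 1: $t$ is independent.} We have $\rk(x,t)=\rk(x,a,t)=\rk(a)+n+1$. If $a$ is independent, then so is $(x,t)$. Otherwise $\rk(x,t)=2n$, and we claim that $x\in\acl(t^{<n})$. If not, apply \eqref{star} to an independent conjugate of $(x,a_{<n})$ over $t^{<n}$. It shows that $a_{<n}$ is independent, a contradiction.

\emph{Step 2: the set to be counted.} For an independent $\tau\in M^{2n}$ let
\[
S'(\tau)=\{(\xi,y)\in M\times Z:(\xi,y_i,\tau^i)\in X\text{ for all }i\}.
\]
This set is finite. Indeed $y\in\acl(\xi,\tau)$ by (X1), and if $\xi\notin\acl(\tau)$ then $y$ is independent, so it is not in $Z$. Let $S(\tau)$ be the set of those $(\xi,y)\in S'(\tau)$ for which $y$ is a circuit and all $(\xi,y_i,\tau^i)$ are incidences. All independent tuples have the same type, so $|S(\tau)|$ does not depend on $\tau$. Note that $(x,a)\notin S(t)$.

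\emph{Step 3: the points of $S(t)$ are coherent.} Let $(\xi,y)\in S(t)$. We have $\rk(\xi,y)\leq n$ and $\rk(t^i/\xi,y)\leq 1$, while $\rk(t)=2n$. So these are equalities, and the $t^i$ are independent over $(\xi,y)$. As $y\in\acl(\xi,t^{<n})$, it follows that $(\xi,t^{<n})$ is independent. In both cases of Step 1 we get
\[
\xi\notin\acl(x,t^{<n})\quad\text{and}\quad t^n\notin\acl(x,\xi,t^{<n}).
\]
By \eqref{star}, $(\xi,y)$ is independent from $x$. So $(x,\xi,y_n)$ has rank $3$, and $(x,\xi,t^n)$ has rank $4$. Thus (X2) applies for every $i\leq n$ and gives $t^i\in\cl(x,a_i,\xi,y_i)$.

It follows that $\dim(\xi,y/x,a)\geq\dim(t/x,a)=nd$. The circuit $y$ is positive, since it has maximal rank in $Z$. So $\xi$ together with any $n-1$ of the $y_i$ has dimension $nd$ over $(x,a)$. Hence $(\xi,y)$ and all the tuples $(x,a_i,\xi,y_i,t^i)$ are coherent, and $(\xi,y)\in\an(x,a,t)$.

\emph{Step 4: they persist when $t$ moves.} The locus of $(\xi,y_i,t^i)$ is contained in $X$ and is the graph of a regular map $y_i=g_i(\xi,t^i)$. The locus of $y$ is contained in $Z$ and is the graph of a regular map $y_n=h(y_{<n})$. Using a chart at $y_n$, put
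\[
\Phi(\xi',\tau)=g_n(\xi',\tau^n)-h\bigl(g_1(\xi',\tau^1),\ldots,g_{n-1}(\xi',\tau^{n-1})\bigr),
\]
where $\xi'$ ranges over the locus of $\xi$ and each $\tau^i$ over the locus of $t^i$. For independent $\tau$, zeros of $\Phi(\cdot,\tau)$ give points of $S'(\tau)$. In particular $\xi$ is an isolated zero of $\Phi(\cdot,t)$.

In characteristic zero, parametrize the locus of $(\xi,y,t)$ over $(x,a)$ by $s=(s_1,\ldots,s_n)$. Then $\Phi(\xi(s),t(s))=0$, and $t^i$ depends only on $s_i$. The derivative of $s_n\mapsto g_n(\xi,t^n(s_n))$, with $\xi$ fixed, is invertible, because both $s_n$ and $y_n$ have dimension $d$ over $(x,a_n,\xi)$. Differentiating the identity with respect to $s_n$ shows that $\partial_{\xi'}\Phi(\xi,t)$ is surjective, hence invertible.

So Fact \ref{roots} applies in both characteristics. Let $t^*$ be coherent, independent and close enough to $t$. We get $(\xi^*,y^*)\in S'(t^*)$ as close to $(\xi,y)$ as we wish, lying on the loci above. Since $S'(t^*)$ is finite and positive over $t^*$, the tuple $(\xi^*,y^*,t^*)$ is coherent. On these loci $\dim(\xi^*,y^*)\leq nd$ and $\dim(t^*/\xi^*,y^*)\leq nd$. As $\dim(t^*)=2nd$, both are equalities. So $y^*$ and the $(\xi^*,y_i^*,t^{*i})$ are generic in their loci. By coherence $(\xi^*,y^*)\in S(t^*)$.

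\emph{Step 5: one point too many.} Take a circuit $a^*$ far along the given sequence. Choose $x^*,s_1^*,\ldots,s_n^*$ successively general over $a^*$ and close to $x,s_1,\ldots,s_n$. Complete them to incidences $(x^*,a_i^*,t^{*i})$ on the loci of the $(x,a_i,t^i)$. Then $t^*$ is close to $t$, and $(x^*,a^*,t^*)$ is coherent of rank $2n$. Since $a^*$ is dependent, the argument of Step 1 gives $x^*\in\acl(t^*)$, so $t^*$ is independent.

Now $S(t^*)$ contains a point near each point of $S(t)$, and it also contains $(x^*,a^*)$, which is near $(x,a)\notin S(t)$. So $|S(t^*)|>|S(t)|$, a contradiction.
\end{proof}

\begin{corollary}\label{rankdrop}
Suppose that a sequence of coherent realizations of a type $q$ of $\M$ converges to $a$. Then $\rk(a)\leq\rk(q)$. If equality holds and $a_i=a_j$, then the $i$-th and $j$-th coordinates are interalgebraic in $q$.
\end{corollary}

\begin{proof}
By Proposition \ref{counting}, a set of coordinates which is a circuit in $q$ is dependent in $a$. This gives the inequality. Suppose that equality holds and $i\neq j$. Choose a basis $I$ of $a$ containing the index $i$. It is also a basis for $q$. The circuit of $q$ contained in $I\cup\{j\}$ is a circuit of $a$, again by the proposition. So it is $\{i,j\}$.
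\end{proof}

From now on we fix a coherent incidence $B=(u,v,t_1,t_2)$. Its locus $C\s X$ is a graph over any three of the four coordinates. We write $v'=f(u',t')$ for $(u',v',t')\in C$.

\subsection{The dimension in positive characteristic}

\begin{prop}\label{dimone}
If $K$ has characteristic $p$, then $d=1$.
\end{prop}

\begin{proof}
For $(x,y,r,\lambda)$ near $(u,v,t_1,u)$ let $h(x,y,r,\lambda)=f(\lambda,r,r')$, where $(x,y,r,r')\in C$. Let $Y$ be the set of $(x,y,r,s,\lambda)$ such that
\[
h(x,y,r,\lambda)=h(x,y,s,\lambda),
\]
inside a small closed polydisc of $\fB$ containing $o=(u,v,t_1,t_1,u)$. After raising to a power of $p$, this is an affinoid variety given by $d$ equations in $5d$ variables. We use the basic facts on such varieties from \cite{BGR}. In particular the smooth points of an irreducible variety are dense in it.

The set $Y$ is contained in the positive set $Y'\s M^5$ which says that $(x,y)$ and some point $(\lambda,y')$ both lie on curves $X_{(r,r')}$ and $X_{(s,s')}$, for some $r',s'$. At an independent point of $Y'$, (X2) would give $r,s\in\acl(x,y,\lambda,y')$, which is absurd. So $\rk Y'\leq4$, and $\dim Y\leq4d$ by Lemma \ref{typical}. Thus $Y$ is a complete intersection, and its local ring at $o$ is connected in codimension one by Hartshorne's theorem \cite{Har}.

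Both $Y_0=\{\lambda=x\}$ and $\{r=s\}$ are components of $Y$ through $o$. So there is a component $Y_1\neq Y_0$ such that $Y_0\cap Y_1$ has a component $W\ni o$ of dimension $4d-1$. These varieties belong to $\fB$.

We need an observation. Let $T\in\fB$ be an irreducible subvariety of a product $P\times P'$ of polydiscs, with a generic point $(b,b')$ such that $\dim(b'/b)=\dim P'$. Then $T=H\times P'$ for a subvariety $H\in\fB$. Indeed, let $H=\{c:\{c\}\times P'\s T\}$. By the identity theorem $H\times P'$ contains that generic point.

Let $w$ be a typical generic point of $W$. Each of its coordinates $x,y,r,s$ has dimension $d$. Otherwise the observation, applied inside $Y_0$, would put the corresponding coordinate of $o$ in a proper subvariety belonging to $\fB$.

Suppose that $d\geq2$. Then none of $x,y,r,s$ is in the closure $\an$ of the other three, so $\rk(w)=4$. The point $w$ is a limit of typical generic points of $Y_1$. These have dimension $4d$, so they have rank $4$ and are coherent. Passing to a subsequence, we may assume that they have the same type. By Corollary \ref{rankdrop}, their coordinates $x$ and $\lambda$ are interalgebraic, so $(y,r,s)$ has dimension $3d$ over $(x,\lambda)$. By the observation, $Y_1$ is defined by conditions on $(x,\lambda)$ alone. Then $W$ is a proper subvariety of $Y_0$ defined by conditions on $x$ alone, contradicting the previous paragraph.
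\end{proof}

\section{Finding a Field}\label{field}

\subsection{A sum and a product}

Identify the locus of $v$ with a neighborhood of $0$ in $V=K^d$, by a chart sending $v$ to $0$. Write $R(u',s,v')$ for $(u',v',s,t_2)\in C$. For $v',v''$ near $v$, define $v'\oplus v''$ by
\[
R(u',t_1,v'),\qquad R(u,s,v''),\qquad R(u',s,v'\oplus v'').
\]
Then $v'\oplus0=v'$ and $0\oplus v''=v''$. Solving the same equations for $v'$ defines a regular map $\ominus$ with $(v'\oplus v'')\ominus v''=v'$.

The map $\oplus$ is analytic, so it is the usual sum up to terms of order at least two. This needs an argument only in characteristic $p$, where $d=1$. Expand $f$ on a polydisc of $\fB$. Replace each of the first two variables by its $p^e$-th power, where $e\in\mathbb Z$ is largest such that all exponents of that variable lie in $p^e\mathbb Z$. For fixed $t_2$ the function is analytic in the two new variables. Its two partial derivatives are non-zero series, so they do not vanish at the generic point $(u,t_1,t_2)$. The implicit function theorem now shows that $\oplus$ is analytic.

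For $e$ near $0$ in $V$, define $s$ by $R(u,s,e)$, and let $t(e)$ be the pair with first coordinate $s$ such that $(u,v,t(e))\in C$. This parametrizes the curves through $(u,v)$, with $t(0)=(t_1,t_2)$. For $\lambda$ near $u$ put
\[
G(\lambda,e)=f(\lambda,t(e))\ominus f(\lambda,t(0)).
\]
Then $G(u,e)=G(\lambda,0)=0$. If $\lambda$ is general over $B$, then $f(\lambda,t(0))$ has dimension $d$ over $(u,v,\lambda)$, by (X2) and coherence. So $G(\lambda,\cdot)$ is invertible near $0$. Expanding on a polydisc, we get
\begin{equation}\label{leading}
G(\lambda,e)=L(\lambda)e^{i}+\text{terms of higher order in }e,\qquad L(u)=0.
\end{equation}
In characteristic zero, $i=1$ and $L(\lambda)$ is a $d\times d$ matrix. In characteristic $p$, $i$ is a positive element of $\mathbb Z[1/p]$ and $L(\lambda)$ is a scalar. In both cases $L$ is regular, invertible on a dense open set, and nowhere locally constant.

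Fix a base $\fB'$ containing $\fB$ and $B$. Call a regular map $P\in\fB'$, with arguments and values in $M$, \emph{algebraic} if the tuples $(B,a,P(a))$ are coherent and realize only finitely many types as $a$ ranges over the arguments which are generic over $\fB'$ and independent over $B$. The maps $\oplus$, $\ominus$ and $G$ are algebraic, since each is computed in finitely many steps which complete an independent triple to an incidence. Their values at such arguments are again generic and not algebraic over $B$. So any composition of them in which no variable is repeated is algebraic.

\subsection{Rescaling}

Let $P(e,a)$ and $Q(e,b)$ be algebraic maps with values in $V$. Here $e$ ranges over a neighborhood of $0$ in $V^l$, and $a,b$ are tuples of elements near $u$. Fix $c\in V^l$ generic over $\fB'$ and a base $\fB''$ containing $\fB'$ and $c$. Put $e(\epsilon)=(\epsilon^{i_1}c_1,\ldots,\epsilon^{i_l}c_l)$ for some positive exponents, and assume that
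\[
P(e(\epsilon),a)=\epsilon^\kappa\tilde P(\epsilon,a),\qquad Q(e(\epsilon),b)=\epsilon^\kappa\tilde Q(\epsilon,b),
\]
with $\tilde P,\tilde Q$ regular near $\epsilon=0$. The exponents are integers in characteristic zero and lie in $\mathbb Z[1/p]$ in characteristic $p$. Write $P_0,Q_0$ for the restrictions of $\tilde P,\tilde Q$ to $\epsilon=0$.

We call $(a,b)$ a \emph{match} over a set $A$ if, for the dimension over $\fB''$ and $A$, both $a$ and $b$ are generic, $P_0(a)=Q_0(b)$ is generic in $V$, and $a$ and $b$ are independent over this common value.

\begin{prop}\label{rescale}
There is a finite $A\s M$ such that every match over $A$ is a dependent tuple of $\M$ over $A$.
\end{prop}

\begin{proof}
Let $r+1$ be the length of $(a,b)$, and put $n=l+1$. If the statement fails, we can choose $(a_j,b_j)$ for $j\leq n$, each of which is a match and an independent tuple over $B$ and the preceding ones. The tuple
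\[
w=(B,v,\ldots,v,a_1,b_1,\ldots,a_n,b_n),
\]
with $l$ copies of $v$, has rank $3+n(r+1)$. We approximate it by coherent tuples of rank $3+l+nr$ realizing finitely many types. Since $n>l$, this contradicts Corollary \ref{rankdrop}.

Split the coordinates of $b_j$ in its chart as $(b'_j,b''_j)$, with $b''_j\in K^d$, so that $Q_0(b'_j,\cdot)$ is invertible near $b''_j$. The tuples $(a_j,b'_j)$ have joint dimension $nrd$ over $\fB''$. Let $\epsilon$ be small and generic over all these data, and put $e=e(\epsilon)$. By Fact \ref{roots} we can move $b''_j$ slightly to get $b_j^*$ with
\[
P(e,a_j)=Q(e,b_j^*).
\]
The tuple consisting of $e$ and all $(a_j,b'_j)$ has dimension $d(l+nr)$ over $\fB'$, as one sees by computing over $\epsilon$. For small $\epsilon$, the map $\tilde P(\epsilon,\cdot)$ is a submersion at $a_j$ in characteristic zero. In characteristic $p$, where $d=1$, it is not constant near $a_j$. So $P(e,a_j)$ has dimension $d$ over $(e,b'_j)$. Hence $(e,b_j^*)$, like $(e,a_j)$, is generic over $\fB'$.

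Replace $(e,a_1,b_1^*,\ldots,a_n,b_n^*)$ by a nearby typical generic point of its locus over $\fB'$, keeping the notation. All the properties above are preserved, and now $(e,a_j)$ and $(e,b_j^*)$ are also independent over $B$. The common value $y_j=P(e,a_j)=Q(e,b_j^*)$ lies in $\cl(B,e,a_j)$ and in $\cl(B,e,b_j^*)$, but not in $\acl(B,e)$. By Lemma \ref{closure}(3), one coordinate of $b_j^*$ is in the closure of $B,e,y_j$ and the other coordinates of $b_j^*$.

So the whole tuple lies in the closure of $B$ and $l+nr$ of its coordinates. By the dimension count these coordinates are generic over $\fB'$, and by typicality they are independent over $B$. Together with $B$, the tuple is therefore coherent of rank $3+l+nr$. Since $P$ and $Q$ are algebraic, there are only finitely many possibilities for its type. As $\epsilon\to0$, these tuples can be chosen to converge to $w$.
\end{proof}

\begin{lemma}\label{chart}
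If $(\lambda,c)$ is generic over $\fB'$, then the map $L(\cdot)c^i$ is invertible near $\lambda$.
\end{lemma}

\begin{proof}
In characteristic $p$ this holds because $d=1$ and $L$ is nowhere locally constant. Assume that the characteristic is zero.

The images of the derivatives of the maps $L(\cdot)c$, at all points and for all $c$, span $V$. Otherwise some non-zero linear form $\ell$ would make $\ell\circ L$ constant, hence zero as $L(u)=0$, whereas $L$ is somewhere invertible. So for some $l$ the map
\[
P_0(\lambda_1,\ldots,\lambda_l)=L(\lambda_1)c_1+\cdots+L(\lambda_l)c_l
\]
is a submersion at some point for some $c$. By the identity theorem this holds for all generic choices.

Apply Proposition \ref{rescale} to $P=Q=G(\lambda_1,e_1)\oplus\cdots\oplus G(\lambda_l,e_l)$, bracketed in any way, with $e(\epsilon)=\epsilon c$. Enlarge the base so that it contains the resulting set $A$. By Lemma \ref{typical} there is a typical match $(\lambda,\lambda')$. It is dependent over $A$, so one of its coordinates, say $\lambda_j$, lies in the closure $\an$ of the others. As $\lambda$ and $\lambda'$ are independent over $P_0(\lambda)$, the element $\lambda_j$ lies in the closure of $L(\lambda_j)c_j$ and the $\lambda_k$ with $k\neq j$.

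So $L(\lambda_j)c_j$ has dimension $d$, and the Jacobian determinant of $L(\cdot)c_j$ is non-zero at $\lambda_j$. By the identity theorem it is non-zero for every generic pair.
\end{proof}

Now apply Proposition \ref{rescale} to
\[
P(e,\lambda,x,w)=G(\lambda,G(x,e_1))\oplus G(w,e_2),\qquad Q(e,y)=G(y,e_2),
\]
with $e(\epsilon)=(\epsilon c_1,\epsilon^ic_2)$ and $\kappa=i^2$. Put $\chi_1(x)=(L(x)c_1^i)^i$ and $\chi_2(y)=L(y)c_2^i$. By \eqref{leading}, the equation $P_0=Q_0$ reads
\begin{equation}\label{affine}
\chi_2(y)=L(\lambda)\chi_1(x)+\chi_2(w).
\end{equation}
By Lemma \ref{chart}, $\chi_1$ and $\chi_2$ are charts near generic points $x^0$ and $w^0$. Choose $\lambda^0$ with $L(\lambda^0)$ invertible, and so close to $u$ that \eqref{affine} has a solution $y$ in the second chart for all $(\lambda,x,w)$ near $(\lambda^0,x^0,w^0)$. Generic triples give matches. So we have proved:

\begin{corollary}\label{affinefamily}
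There is a base $\fB_1$ such that, for every triple $(\lambda,x,w)$ near $(\lambda^0,x^0,w^0)$ which is generic over $\fB_1$, the quadruple $(\lambda,x,w,y)$ given by \eqref{affine} is dependent over $A_1=\fB_1\cap M$.
\end{corollary}

\subsection{Finding a Group}

\begin{prop}\label{final}
$\M$ interprets an algebraically closed field.
\end{prop}

\begin{proof}
Dimensions and typicality now refer to $\fB_1$, and ranks are taken over $A_1$. Use $\chi_1$ and $\chi_2$ as coordinates. For $\pi=(\lambda,w)$ in a polydisc around $(\lambda^0,w^0)$, equation \eqref{affine} defines an affine automorphism $f_\pi:x\mapsto y$ of $V$.

A \emph{word} of length $n$ is a product of $n$ maps of the form $f_{\pi'}^{-1}f_\pi$. For generic parameters, its dimension $m_n$ as a point of the affine group depends only on $n$. In characteristic zero it is the generic rank of an analytic map. In characteristic $p$ it equals $2$. In both cases $m_n>d$, because $w$ contributes all small translations and $L$ is nowhere locally constant.

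Choose $n$ with $m=m_n$ maximal. If $\alpha,\beta$ are words of length $n$ with jointly generic parameters, then $\dim(\beta\alpha)\leq m$, and any two of $\alpha,\beta,\beta\alpha$ determine the third. So all three have dimension $m$ and they are pairwise independent.

Consider the following tuple from $M$. It starts with the parameters of $\alpha$ and $\beta$, all close to $(\lambda^0,w^0)$, and with points $\xi_0,\ldots,\xi_d,x_0,\ldots,x_d$ close to $x^0$. It continues with all the values which occur in computing
\[
\alpha(\xi_j),\quad\beta(\xi_j),\quad\beta\alpha(\xi_j),\quad y_j=\alpha(x_j),\quad z_j=\beta\alpha(x_j)
\]
one factor at a time. These tuples form a cell, with the initial part as free coordinates. At a typical generic point each new value is algebraic over the preceding entries, by Corollary \ref{affinefamily}. So the dimension of the whole tuple is $d$ times its rank. Typicality gives $\dim(b/c)\leq d\rk(b/c)$ for all subtuples, and by additivity all these inequalities are equalities.

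By the Kuratowski--Ulam theorem we can fix the parameters and the $\xi_j$ so that the tuple is typical and generic for a comeager set of $(x_0,\ldots,x_d)$. Take a countable elementary substructure containing $A_1$ and these fixed elements. There are countably many types over it, and each is a Borel set. So there is a non-meager Borel set of $x$ on which the type of $(x,\alpha(x),\beta\alpha(x))$ is constant. Choose $x_0,\ldots,x_d$ in that set so that the whole tuple is typical and generic.

Work over $\xi_0,\ldots,\xi_d$, and put
\[
a=(\alpha(\xi_j))_j,\qquad b=(\beta(\xi_j))_j,\qquad c=(\beta\alpha(\xi_j))_j .
\]
An affine map is determined by its values at $d+1$ generic points. Since rank is proportional to dimension, $(a,b,c,x_0,y_0,z_0)$ satisfies conditions (1)--(3) of Fact \ref{config}, with $r=m/d>1$. For the same reason $a$ is algebraic over the pairs $(x_j,y_j)$, $j\leq d$. These form a Morley sequence in the strong type of $(x_0,y_0)$ over $a$, so they are independent from $a$ over its canonical base. Hence $a$ is algebraic over $\Cb(x_0,y_0/a)$. The same argument applies to $b$ and $c$, which gives (4). As $r\geq2$, we get a field.
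\end{proof}

\begin{proof}[Proof of Theorem \ref{onefamily}]
Replace $\M$ by its reduct to the graph of the family, and let $\mathcal L$ consist of this relation. A point $(z,t)$ of maximal rank in the graph is positive. Since the family is almost disjoint, $t$ is algebraic over $\Cb(z/t)$, so \eqref{nonlinear} holds. Apply Propositions \ref{goodfamily} and \ref{final}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal L$ consist of the basic relations and their complements, which are all $\sigma$-analytic. Apply Propositions \ref{witness}, \ref{goodfamily} and \ref{final}.
\end{proof}

\section{Imperfect Case}\label{imperfectCase}

\begin{proof}[Proof of Theorem \ref{imperfect}]
Take $\theta\in K\setminus K^p$. The polynomial $x^p+\theta y^p$ is injective on $K^2$. By iterating it and fixing one argument, we obtain, for any sequence $(n_j)$, injective polynomial maps $\iota_j:K^{n_j}\to K$ with disjoint images. The ultrametric space $K$ has a countable dense subset, so it embeds in $\mathbb N^{\mathbb N}$. The lexicographic order induces a linear order $<$ on $K$ which is open in $K^2$.

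We may assume that the theory has Skolem functions. Let $J\supseteq(K,<)$ be a dense linear order without endpoints, and form an Ehrenfeucht--Mostowski model generated by indiscernibles indexed by $J$. In a term $\tau(x_1<\cdots<x_n)$, call an argument \emph{essential} if moving it alone, keeping the order, changes the value. By indiscernibility and density, the value depends only on the essential arguments. Conversely the value determines the set of essential arguments: given two expressions for it, first make the inessential arguments distinct from all the others, and then move an argument which occurs in only one expression. Call this set the \emph{support} of the element.

The elements with support in $K$ are closed under the Skolem functions, so they form an uncountable model. The elements with a given support of size $n$ are indexed by a countable set depending only on $n$. So the model is a countable disjoint union of sets $U_j$, where $U_j$ is the open set of increasing tuples in $K^{n_j}$. Whether a formula holds of some elements depends only on their indices $j$ and on the order type of their supports. The tuples of a given order type are the image of an open set under a map which repeats coordinates. After we transport the model to $K$ by the maps $\iota_j$, its universe and all its $\emptyset$-definable relations are $\sigma$-analytic.

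Applying this to the theory of Hrushovski's strongly minimal set \cite{Hru} gives a counterexample to Theorem \ref{main} over $K$.
\end{proof}

\begin{thebibliography}{GHLLM03}

\bibitem[Abh64]{Abh} S. S. Abhyankar, \emph{Local Analytic Geometry}, Academic Press, 1964.

\bibitem[Art57]{Art} E. Artin, \emph{Geometric Algebra}, Interscience, 1957.

\bibitem[BGR84]{BGR} S. Bosch, U. G\"untzer and R. Remmert, \emph{Non-Archimedean Analysis}, Springer, 1984.

\bibitem[Cas22]{Cas} B. Castle, Restricted trichotomy in characteristic zero, arXiv:2209.00730.

\bibitem[Cas24]{CasO} B. Castle, The o-minimal Zilber conjecture in higher dimensions, arXiv:2406.09285.

\bibitem[CH24]{CH} B. Castle and A. Hasson, Strongly minimal relics of $T$-convex fields, arXiv:2410.22442.

\bibitem[CHY24]{CHY} B. Castle, A. Hasson and J. Ye, Zilber's trichotomy in Hausdorff geometric structures, arXiv:2405.02209.

\bibitem[EHP18]{EHP} P. Eleftheriou, A. Hasson and Y. Peterzil, Strongly minimal groups in o-minimal structures, arXiv:1810.01650.

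\bibitem[GHLLM03]{GHLLM} S. Goncharov, V. Harizanov, M. Laskowski, S. Lempp and C. McCoy, Trivial, strongly minimal theories are model complete after naming constants, \emph{Proc. Amer. Math. Soc.} 131 (2003).

\bibitem[Har62]{Har} R. Hartshorne, Complete intersections and connectedness, \emph{Amer. J. Math.} 84 (1962).

\bibitem[HOP24]{HOP} A. Hasson, A. Onshuus and S. Pinzon, Strongly minimal group relics of algebraically closed valued fields, arXiv:2401.14618.

\bibitem[HS17]{HS} A. Hasson and D. Sustretov, Incidence systems on Cartesian powers of algebraic curves, preprint, 2017.

\bibitem[Hru93]{Hru} E. Hrushovski, A new strongly minimal set, \emph{Ann. Pure Appl. Logic} 62 (1993).

\bibitem[HZ96]{HZ} E. Hrushovski and B. Zilber, Zariski geometries, \emph{J. Amer. Math. Soc.} 9 (1996).

\bibitem[Kec95]{Kec} A. Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.

\bibitem[Koi03]{Koi} P. Koiran, The theory of Liouville functions, \emph{J. Symbolic Logic} 68 (2003).

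\bibitem[KR14]{KR} P. Kowalski and S. Randriambololona, Strongly minimal reducts of valued fields, arXiv:1408.3298.

\bibitem[Lip93]{Lip} L. Lipshitz, Rigid subanalytic sets, \emph{Amer. J. Math.} 115 (1993).

\bibitem[Pil96]{Pil} A. Pillay, \emph{Geometric Stability Theory}, Oxford University Press, 1996.

\bibitem[Pin22]{Pin} S. Pinzon, Strongly minimal reducts of ACVF, arXiv:2211.00267.

\bibitem[Rab93]{Rab} E. Rabinovich, \emph{Definability of a Field in Sufficiently Rich Incidence Systems}, QMW Maths Notes 14, 1993.

\bibitem[Wil05]{Wil} A. Wilkie, Liouville functions, in \emph{Logic Colloquium 2000}, Lecture Notes in Logic 19, 2005.

\bibitem[Zil05]{Zil} B. Zilber, Analytic and pseudo-analytic structures, in \emph{Logic Colloquium 2000}, Lecture Notes in Logic 19, 2005.

\end{thebibliography}
\end{document}
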